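\documentclass[12pt,a4paper]{article}
\usepackage{amsthm,amsmath,amssymb,hyperref}
\newcommand\abs[1]{\lvert #1\rvert}
\newcommand\tw{\operatorname{tw}}
\newcommand\bd{\operatorname{bd}}
\newtheorem{THM}{Theorem}[section]
\newtheorem{LEM}[THM]{Lemma}
\newtheorem{COR}[THM]{Corollary}
\newtheorem{PROP}[THM]{Proposition}
\newtheorem*{THMMAIN}{Theorem \ref{thm:main}}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\title{An Approximation Scheme for Treewidth \\ of Planar and Minor-Free Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper, we consider the problem of approximating the \emph{treewidth} of a graph in polynomial time. For planar graphs, the best known ratio has been $3/2$ since the work of Seymour and Thomas in 1994. We show that the ratio $1+\varepsilon$ can be attained for every $\varepsilon>0$, and that the same holds for every class of graphs that excludes a fixed minor.

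Our method resembles the description of graphs of width two through cell completions and trees of cycles. We cut each separating curve into a body with a bounded number of sides and fans of short triangles. There are only polynomially many bodies, and we prove that a tree decomposition of almost optimal width can be recovered by gluing them. We also obtain an additive error of $O(\sqrt{k})$ in time $n^{O(\sqrt{k})}$, where $k$ is the treewidth.
\end{abstract}

\section{Introduction}
\label{section:introduction}

Most algorithms that exploit small \emph{treewidth} need a tree decomposition as part of their input, and their running time is exponential in its width. Computing the treewidth is NP-hard~\cite{ACP87}. For planar graphs, the complexity of the problem is a long-standing open question; see \cite[Question 3]{Kuhn26} for a recent statement. Seymour and Thomas~\cite{ST94} gave a polynomial time algorithm for the branchwidth of planar graphs. By an inequality of Robertson and Seymour~\cite{RS10}, it approximates their treewidth within a factor $3/2$. To our knowledge, no better ratio has been obtained since, and it has been open whether planar treewidth admits a polynomial time approximation scheme.

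In this paper, we give such a scheme. It works not only for planar graphs, but for every proper minor-closed class.

\begin{THMMAIN}
For every graph $H$ there is an algorithm that, given $\varepsilon\in(0,1]$ and an $H$-minor-free graph $G$ with $n$ vertices, computes a tree decomposition of $G$ of width at most $(1+\varepsilon)\tw(G)$ in time $f(\varepsilon)\,n+n^{O(1/\varepsilon)}$. The function $f$ and the hidden constant depend only on $H$.
\end{THMMAIN}

\noindent We do not determine whether planar treewidth can be computed exactly in polynomial time.

Table~\ref{table:overview} compares the theorem with earlier results. The ratio $3/2$ was extended to graphs excluding a single-crossing minor by Demaine et al.~\cite{DHNRT04}. Feige, Hajiaghayi and Lee~\cite{FHL08} obtained a ratio depending on $H$ for $H$-minor-free graphs, and the ratio $O(\sqrt{\log \tw(G)})$ for general graphs. Korhonen and Lokshtanov~\cite{KL23} reached the ratio $1+\varepsilon$ for general graphs, but in time exponential in the treewidth. Bonnet~\cite{Bonnet25} proved that general graphs admit no polynomial time approximation scheme unless P${}={}$NP; see also~\cite{Bonnet26}. Thus, if P${}\ne{}$NP, a minor-closed class admits such a scheme if and only if it is not the class of all graphs.

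\begin{table}[t]
\begin{center}
\begin{tabular}{|l|c|c|}
\hline
Graph class & Earlier ratio & This paper \\
\hline
planar & $3/2$ \cite{ST94} & $1+\varepsilon$ \\
single-crossing-minor-free & $3/2$ \cite{DHNRT04} & $1+\varepsilon$ \\
Euler genus at most $g$ & depends on $g$ \cite{FHL08} & $1+\varepsilon$ \\
$H$-minor-free & depends on $H$ \cite{FHL08} & $1+\varepsilon$ \\
\hline
\end{tabular}
\end{center}
\caption{Ratios for treewidth that can be attained in polynomial time.}
\label{table:overview}
\end{table}

Our method resembles the way in which Bodlaender, Kratsch, Kreuzen, Kwon and Ok~\cite{BKKKO} construct decompositions of width two. Following Bodlaender and Kloks~\cite{BK93}, they add virtual edges to a graph to form its \emph{cell completion}, and view the result as a \emph{tree of cycles}, made of body cycles and triangles. Each cycle is decomposed as a fan, and the decompositions are glued along the shared edges. We apply this terminology to the separating curves of an embedded graph of large treewidth. Our virtual edges are shortest paths with about $\varepsilon\tw(G)$ vertices. They cut each curve of an optimal decomposition into a body with $O(1/\varepsilon)$ sides and fans of short triangles. The bodies can be enumerated. They may cross themselves and each other, so we glue them by addition modulo two, and remove the overlaps afterwards.

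Several other ingredients have known origins. The description of planar decompositions by connected regions and theta-shaped curves goes back to \cite{ST94,BMT03}. Sums of cycles made of shortest paths were used by Horton~\cite{Horton87}, and the corners of our bodies resemble the portals of Arora et al.~\cite{AGKKW98}. The removal of overlaps is an algorithmic form of the uncrossing arguments in \cite{BS91,AMNT09}, and the recursion on a set $W$ is that of Robertson and Seymour~\cite{RS13}.

Section~\ref{section:preliminaries} contains the definitions, including the \emph{surface models} on which the algorithm works. In Section~\ref{section:partial}, we explain how overlapping partial decompositions are combined. Section~\ref{section:completion} contains the main argument. Together, these sections already cover planar graphs and graphs of bounded genus. In Section~\ref{section:minorfree}, we construct surface models for minor-free graphs and prove Theorem~\ref{thm:main}. We close with some questions in Section~\ref{section:conclusions}.

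\section{Preliminaries}
\label{section:preliminaries}

The input graph $G=(V,E)$ is simple and undirected. For $A\subseteq E$, we write $V(A)$ for the set of ends of edges in $A$, and we put
\[\bd(A)=V(A)\cap V(E\setminus A).\]

\subsection{Tree Decompositions}

A \emph{tree decomposition} of a graph consists of a tree and a \emph{bag} $B_t$ of vertices for each node $t$, such that both ends of each edge lie in a common bag, and the nodes whose bags contain a given vertex form a nonempty subtree. Its \emph{width} is the largest size of a bag minus one, and $\tw(G)$ is the least possible width.

We use the following standard facts. Treewidth does not increase under taking minors. Every clique lies in a bag. A connected subgraph that meets the bags of two adjacent nodes meets their intersection. For every $W\subseteq V$, there is a node $t$ such that each component of $G-B_t$ has at most $\abs{W}/2$ vertices of $W$.

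\subsection{Triangulations}

A \emph{triangulation} is a loopless multigraph $\Gamma$ embedded in a connected closed surface so that every face is a disc bounded by a cycle of length three. We denote its set of faces by $\Phi$. Sets of faces and sets of edges are added modulo two, and a path is identified with its edge set.

For $F\subseteq\Phi$, the \emph{boundary} $\partial F$ is the set of edges having a face of $F$ on exactly one side. The map $\partial$ is linear, and $\partial F=\emptyset$ only for $F=\emptyset$ and $F=\Phi$. The boundaries form a subspace of the cycle space of $\Gamma$, whose codimension is the Euler genus of the surface.

A set of faces is \emph{connected} if it induces a connected subgraph of the dual graph. It is a \emph{bond} if it and its complement are both nonempty and connected. For every face $f$, the set $\Phi\setminus\{f\}$ is connected, because the three neighbours of $f$ are joined through the other faces at the vertices of $f$.

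An embedded loopless multigraph can be \emph{extended} to a triangulation of no larger Euler genus in polynomial time. Here every new edge has a new end, the cyclic order of the old edges at each vertex is kept, and so are any prescribed triangular faces. To do this, we keep only the rotation system, and connect the components through new vertices. Into each face that is not prescribed we put a new cycle and a new central vertex, and we triangulate the resulting annulus and disc.

\subsection{Surface Models}

\begin{definition}\label{def:model}
Let $W\subseteq V$ and let $a$ be a positive integer. An \emph{$a$-model} of $(G,W)$ consists of a triangulation $\Gamma$ of Euler genus at most $a$, a set $U\subseteq V(\Gamma)\cap V$ of \emph{real} vertices, a set $R\subseteq V$ with $\abs{R}\le a$, a \emph{label} $L(e)\subseteq V$ for each edge $e$ of $\Gamma$, and a map $\varphi:E\to\Phi$, such that the following hold.
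\begin{enumerate}
\item[(M1)] The simple graph underlying $\Gamma[U]$ is a minor of $G$.
\item[(M2)] The labels along any path of $\Gamma$ contain at most $a$ vertices in total.
\item[(M3)] For every $F\subseteq\Phi$,
\[\bd(\varphi^{-1}(F))\subseteq R\cup\bigl(V(\partial F)\cap U\bigr)\cup\bigcup_{e\in\partial F}L(e).\]
\item[(M4)] For each face $f$, we are given a set $Y_f\subseteq V$ with $\abs{Y_f}\le a$, and a partition of $\varphi^{-1}(f)$ into sets $A$ with $\bd(A)\subseteq Y_f$ and $\abs{(V(A)\setminus Y_f)\cap W}\le\abs{W}/2$.
\end{enumerate}
\end{definition}

The \emph{weight} $w(\Theta)$ of a subgraph or vertex set $\Theta$ of $\Gamma$ is its number of real vertices.

\subsection{A Simple Case}

\begin{PROP}\label{prop:surface}
Given an embedding of $G$ of Euler genus $g$, a $\max\{3,g\}$-model of $(G,W)$ can be computed in polynomial time for every $W\subseteq V$.
\end{PROP}

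\begin{proof}
Extend $G$ to a triangulation $\Gamma$. Let $U=V$, let $R$ and all labels be empty, and let $\varphi$ map each edge to a face containing it. Then (M1) and (M2) are clear. A vertex of $\bd(\varphi^{-1}(F))$ lies on a face in $F$ and on a face outside $F$, so it is an end of an edge of $\partial F$. This is (M3). For (M4), take $Y_f=V(f)\cap U$ and the partition into single edges.
\end{proof}

\section{Partial Decompositions}
\label{section:partial}

In this section, we reduce our problem to a covering problem in which overlaps are allowed. We fix positive integers $s\le K$ and a set $W\subseteq V$ with $\abs{W}=2s+1$.

\begin{definition}
A \emph{partial decomposition} of $A\subseteq E$ is a rooted tree decomposition of the graph $(V(A),A)$ in which some leaves other than the root are declared \emph{open}, such that the following hold.
\begin{itemize}
\item The root bag contains $\bd(A)$.
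\item The bag of each node that is not open has at most $K$ vertices.
\item If an open leaf has bag $B$ and its parent has bag $B'$, then $\abs{B\cap B'}\le s$ and $\abs{(B\setminus B')\cap W}\le s$.
\end{itemize}
A \emph{cover} of $A$ is a partial decomposition of a set $D$ with $A\subseteq D\subseteq E$.
\end{definition}

Whenever a bag is contained in the bag of its parent, we merge the node into its parent. Hence partial decompositions have at most $n+1$ nodes.

We call $A\subseteq E$ \emph{small} if there is a set $Y\supseteq\bd(A)$ with $\abs{Y}\le s$ and $\abs{(V(A)\setminus Y)\cap W}\le s$. A small set has a partial decomposition, with root bag $Y\cap V(A)$ and one open leaf with bag $V(A)$. If $\abs{\bd(A)}\le s$, then $A$ or $E\setminus A$ is small, since $V(A)\setminus\bd(A)$ and $V(E\setminus A)\setminus\bd(A)$ are disjoint.

\subsection{Gluing Covers}

\begin{PROP}\label{prop:union}
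Let $A_1,A_2\subseteq E$ with $\abs{\bd(A_1)\cup\bd(A_2)}\le K$. From covers of $A_1$ and $A_2$, a cover of $A_1\cup A_2$ can be computed in polynomial time.
\end{PROP}

For the proof, we first restrict a cover to a subset.

\begin{LEM}\label{lem:restrict}
Given $A\subseteq D\subseteq E$ and a partial decomposition of $D$, we can find in polynomial time either a partial decomposition of $A$, or a set $X$ with $A\subseteq X\subseteq D$ and $\abs{\bd(X)}<\abs{\bd(A)}$.
\end{LEM}

\begin{proof}
We apply Menger's theorem to $\bd(A)$ and $\bd(D)$ in the graph $G'=(V(D),D\setminus A)$.

\smallskip
\noindent\emph{Case 1. A set $S$ with $\abs{S}<\abs{\bd(A)}$ meets all paths of $G'$ from $\bd(A)$ to $\bd(D)$.}
Let $C$ be the set of vertices reachable from $\bd(A)\setminus S$ in $G'-S$. Let $X$ consist of $A$ and all edges of $G'$ with an end in $C$. Suppose that $v\in\bd(X)\setminus S$. Then $v\in C$, so all edges of $D$ at $v$ lie in $X$. Hence $v\in\bd(D)$, contrary to the choice of $S$. Therefore $\bd(X)\subseteq S$.

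\smallskip
\noindent\emph{Case 2. There are disjoint paths $P_x$ in $G'$, one from each $x\in\bd(A)$ to $\bd(D)$.}
The path $P_x$ meets $V(A)$ only in $x$. In every bag, replace the vertices of each $P_x$ by $x$, and delete all other vertices outside $V(A)$. We obtain a tree decomposition of $(V(A),A)$ whose root bag contains $\bd(A)$, and no bag has grown.

Consider an open leaf and its parent, with old bags $B$ and $B'$. If $P_x$ meets both, then it meets $B\cap B'$. So the intersection of the two bags has not grown. A vertex of the new leaf bag that is not in the new parent bag cannot lie in the root bag. Thus it is not in $\bd(A)$, and it belongs to $B\setminus B'$. So we have a partial decomposition of $A$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:union}]
Let the given covers be partial decompositions of $D_1$ and $D_2$. Since $\bd(A_2\setminus A_1)\subseteq\bd(A_1)\cup\bd(A_2)$, we may assume that $A_1$ and $A_2$ are disjoint. Put $Y=\bd(A_1)\cup\bd(A_2)$, and apply Lemma~\ref{lem:restrict} to $A_i\subseteq D_i$ for $i=1,2$.

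If we obtain two partial decompositions, we join their roots to a new root with bag $Y$. This set contains both $V(A_1)\cap V(A_2)$ and $\bd(A_1\cup A_2)$, so we are done.

Otherwise, by symmetry, we obtain $X$ with $A_1\subseteq X\subseteq D_1$ and $\abs{\bd(X)}<\abs{\bd(A_1)}$. We replace $(A_1,A_2)$ by $(X,A_2\setminus X)$. The new sets are disjoint, they lie in $D_1$ and $D_2$, and their union contains the old union. A vertex of $\bd(A_2\setminus X)\setminus\bd(X)$ is not incident with $X$, so it lies in $\bd(A_2)\setminus\bd(A_1)$. Therefore,
\[\abs{\bd(X)\cup\bd(A_2\setminus X)}\le\abs{\bd(X)}+\abs{Y}-\abs{\bd(A_1)}<\abs{Y}.\]
So we reach the first outcome after at most $\abs{Y}$ repetitions.
\end{proof}

\subsection{Closing the Open Leaves}

\begin{PROP}\label{prop:recursion}
Suppose that a procedure, given an induced subgraph $G'$ of $G$ and a set $W$ of $2s+1$ of its vertices, either returns a partial decomposition of $E(G')$ in $G'$ or correctly reports that $\tw(G')\ge k$. Then, with polynomial overhead, we can either find a tree decomposition of $G$ with bags of size at most $K+2s+1$ or correctly report that $\tw(G)\ge k$.
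\end{PROP}

\begin{proof}
Given $G'$ and $W_0\subseteq V(G')$ with $\abs{W_0}\le 2s$, we construct recursively such a decomposition of $G'$ with $W_0$ in the root bag. We start with $(G,\emptyset)$.

If $G'$ has at most $2s+1$ vertices, one bag suffices. Otherwise, enlarge $W_0$ to a set $W$ of $2s+1$ vertices and call the procedure. If it reports $\tw(G')\ge k$, we stop. If not, we add singleton bags for the isolated vertices of $G'$.

For each open leaf, with bag $B$ and parent bag $B'$, the set $W'=B\cap(B'\cup W)$ has at most $2s$ vertices. We solve $(G'[B],W')$ recursively. We then add $W$ to the bags of all nodes that are not open, and replace each open leaf by the decomposition computed for it, attached at its root. The result is a tree decomposition of $G'$ as required.

The sets $B\setminus W'$ are pairwise disjoint subsets of $V(G')\setminus W$, and $W\ne W_0$. Hence the procedure is called at most $n$ times.
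\end{proof}

\section{Cell Completions of Separating Curves}
\label{section:completion}

In this section, we use a surface model to find a partial decomposition of $E$. For positive integers $a$, $k$ and $\eta\ge 2$, we put
\begin{align*}
M&=\lceil k/(\eta-1)\rceil+6(a+2), & s&=(3a+3)(\eta+a)+a,\\
m&=3M+3a+6, & K&=k+6M+(3a+6)\eta+(m+1)a.
\end{align*}
Note that $a\le s\le K$. We prove the following.

\begin{THM}\label{thm:model}
Given $G$, a set $W$ of $2s+1$ vertices and an $a$-model of $(G,W)$, we can either find a partial decomposition of $E$ or correctly report that $\tw(G)\ge k$, in time $(n+\abs{\Phi})^{O(m)}$.
\end{THM}

\subsection{The Marking Algorithm}

For vertices $u,v$ of $\Gamma$, fix a path $P(u,v)=P(v,u)$ of least weight between them; the path $P(u,u)$ has no edges. We say that $u$ and $v$ are \emph{close} if $w(P(u,v))\le\eta$. A \emph{side} is either an edge of $\Gamma$ or a path $P(u,v)$ with $u$ and $v$ close. Every side has weight at most $\eta$. The sides play the role of the edges of a cell completion.

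Let $\sigma$ be a side with ends $u$ and $v$, and let $x$ be close to both. The \emph{cell} with apex $x$ and base $\sigma$ is
\[C(x,\sigma)=P(x,u)+\sigma+P(x,v).\]
It belongs to the cycle space of $\Gamma$. Choose a maximal family of cells that is linearly independent modulo boundaries, and let $\mathcal Z$ be its span. The family has at most $a$ members, and we call their sides \emph{basic}. So there are at most $3a$ basic sides, and the only boundary in $\mathcal Z$ is $\emptyset$. On the sphere, $\mathcal Z=\{\emptyset\}$.

For each cell $C(x,\sigma)$, there is $z\in\mathcal Z$ such that $C(x,\sigma)+z$ is the boundary of two complementary sets of faces. This boundary is a sum of at most $3a+3$ sides. By (M2) and (M3), each of the two sets $F$ satisfies $\abs{\bd(\varphi^{-1}(F))}\le s$. Hence one of them has a small preimage. We choose such a set and denote it by $T(x,\sigma)$. Thus,
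\begin{equation}\label{eq:filling}
\partial T(x,\sigma)\in C(x,\sigma)+\mathcal Z .
\end{equation}

Let $\mathcal F$ be the family of all sets of faces whose boundary is a sum of at most $m$ sides. The algorithm \emph{marks} members of $\mathcal F$ by the following rules, for as long as possible.
\begin{enumerate}
\item Every single face and every set $T(x,\sigma)$ is marked.
\item If $F_1$ and $F_2$ are marked, $F_1+F_2\in\mathcal F$, and
\[\abs{\bd(\varphi^{-1}(F_1))\cup\bd(\varphi^{-1}(F_2))}\le K,\]
then $F_1+F_2$ is marked.
\end{enumerate}

\begin{LEM}\label{lem:sound}
In time $(n+\abs{\Phi})^{O(m)}$, we can compute all marked sets $F$, together with a cover of $\varphi^{-1}(F)$ for each of them.
\end{LEM}

\begin{proof}
There are $O(\abs{\Phi}^2)$ sides, and a boundary determines a set of faces up to complementation. So $\mathcal F$ can be listed within the stated time.

The preimage of $T(x,\sigma)$ is small. The parts of the preimage of a face $f$ in (M4) are small, and $\bd(A)\subseteq Y_f$ for every union $A$ of these parts. So Proposition~\ref{prop:union} combines them into a cover of $\varphi^{-1}(f)$. For the second rule, we apply the same proposition, since $\varphi^{-1}(F_1+F_2)\subseteq\varphi^{-1}(F_1)\cup\varphi^{-1}(F_2)$.
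\end{proof}

It remains to prove that $\Phi$ is marked whenever $\tw(G)<k$.

\subsection{Splitting Bonds}

From now on, we assume that $\tw(G)<k$. By (M1), $\Gamma[U]$ has a tree decomposition with bags of size at most $k$. We add all vertices outside $U$ to every bag, and obtain a tree decomposition of $\Gamma$ whose bags $B_t$ have weight at most $k$. This decomposition is used only in the analysis. A bond $F$ is \emph{displayed} if $V(\partial F)$ is contained in a bag.

\begin{LEM}\label{lem:split}
Every displayed bond $F$ with at least two faces has a partition into bonds $F_1$ and $F_2$ such that $V(\partial F_1\cup\partial F_2)$ is contained in a bag.
\end{LEM}

\begin{proof}
A \emph{rim face} is a face of $F$ with an edge in $\partial F$. There are at least two rim faces, because deleting one face does not disconnect the dual graph.

Call a node $t$ \emph{relevant} if $V(\partial F)\subseteq B_t$. The \emph{$t$-regions} are the components of the dual graph after deleting the duals of all edges with both ends in $B_t$. The boundary of a union of $t$-regions has all its vertices in $B_t$. If $t$ is relevant, then $F$ is such a union.

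We claim that for some relevant $t$, the rim faces do not all lie in one $t$-region. Suppose otherwise, and let $t$ be relevant. The region containing the rim faces has at least two faces, so each of its faces has a vertex outside $B_t$. All these vertices lie in a single component $C_t$ of $\Gamma-B_t$. Let $t'$ be the neighbour of $t$ in the direction of the bags that meet $C_t$. Every vertex of $\partial F$ lies in $B_t$ and on a rim face. It therefore has a neighbour in $C_t$, and so it lies in $B_{t'}$. Hence $t'$ is relevant as well.

Following the arrows $t\to t'$, we find adjacent relevant nodes $t$ and $t'$ that point to each other. A rim face has a vertex in $C_t$ and a vertex in $C_{t'}$. The first occurs only in bags on the side of $t'$, and the second only in bags on the side of $t$. This is impossible, as the vertices of a face lie in a common bag. The claim follows.

Take such a node $t$, and two $t$-regions containing rim faces. Since $F$ is connected, its $t$-regions can be distributed over two connected sets $F_1$ and $F_2$, each containing one of these two regions. Both sets are adjacent to the connected set $\Phi\setminus F$, so both are bonds.
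\end{proof}

A \emph{division} of a subgraph $\Theta$ of $\Gamma$ is a partition of its edges into paths of weight at most $\eta$, called \emph{segments}, whose inner vertices have degree two in $\Theta$.

\begin{LEM}\label{lem:division}
In Lemma~\ref{lem:split}, the graph $\Theta=\partial F_1\cup\partial F_2$ has a division with at most $M$ segments. Each segment is contained in exactly two of $\partial F$, $\partial F_1$ and $\partial F_2$, and has no edge in the third.
\end{LEM}

\begin{proof}
The sets $F_1$, $F_2$ and $\Phi\setminus F$ are connected, so every set of faces with boundary in $\Theta$ is a union of some of them. Hence the boundaries contained in $\Theta$ form a space of dimension two, and the cycle space of $\Theta$ has dimension at most $a+2$. Also, $\Theta$ has minimum degree at least two. It therefore consists of at most $3(a+2)$ paths and cycles that meet only at their ends, where a cycle has one end.

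Cut each of them at every $(\eta-1)$-th real inner vertex, and cut once more any cycle that remains. Since $w(\Theta)\le k$, this gives a division with at most $M$ segments. The last statement holds because $\partial F=\partial F_1+\partial F_2$ and all degrees in a boundary are even.
\end{proof}

\subsection{Bodies and Fans}

For a segment $Q$ with ends $u$ and $v$, let $\sigma(Q)=Q$ if $Q$ is a single edge, and let $\sigma(Q)=P(u,v)$ otherwise. Any two vertices of $Q$ are close, and $w(\sigma(Q))\le w(Q)$.

A \emph{frame} is a set of sides consisting of
\begin{itemize}
\item the basic sides,
\item at most six arbitrary sides, and
\item the sides $\sigma(Q)$, where $Q$ runs through a division with at most $3M$ segments of a possibly empty subgraph of weight at most $k$.
\end{itemize}

\begin{LEM}\label{lem:frame}
If $F_1$ and $F_2$ are marked, and $\partial F_1$ and $\partial F_2$ are sums of sides from one frame, then $F_1+F_2$ is marked.
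\end{LEM}

\begin{proof}
A frame has at most $m$ sides, so $F_1+F_2\in\mathcal F$. Segments share only their ends, so the sides $\sigma(Q)$ have total weight at most $k+6M$. The other sides have total weight at most $(3a+6)\eta$. By (M2), the labels on the frame contain at most $ma$ vertices. Since $\abs{R}\le a$, property (M3) shows that the second rule applies.
\end{proof}

The next lemma says that a fan of cells does not depend on its apex.

\begin{LEM}\label{lem:fan}
Suppose that $\Phi$ is not marked. For every segment $Q$, the set
\[T(Q)=T(x,\sigma(Q))+\sum_{e\in Q}T(x,e)\]
is the same for all vertices $x$ of $Q$. Moreover, $\partial T(Q)\in Q+\sigma(Q)+\mathcal Z$.
\end{LEM}

\begin{proof}
Let $x$ and $y$ be vertices of $Q$, and let $\sigma$ be a side with ends $u$ and $v$ on $Q$. By definition,
\[C(x,\sigma)+C(y,\sigma)+C(x,P(y,u))+C(x,P(y,v))=\emptyset .\]
By~\eqref{eq:filling}, the set
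\[S=T(x,\sigma)+T(y,\sigma)+T(x,P(y,u))+T(x,P(y,v))\]
has its boundary in $\mathcal Z$. So $\partial S=\emptyset$, and $S$ is $\emptyset$ or $\Phi$. The four cells involve at most six sides. Three applications of Lemma~\ref{lem:frame} show that $S$ is marked, and therefore $S=\emptyset$.

The edges of $Q$ together with $\sigma(Q)$ form a closed walk of sides. We add the identities $S=\emptyset$ over these sides. Each term $T(x,P(y,u))$ occurs twice, and what remains is the first statement. The second follows from~\eqref{eq:filling}, since each path $P(x,u)$ also occurs twice.
\end{proof}

Suppose that $\Phi$ is not marked. For a displayed bond $F$ and a division $\mathcal Q$ of $\partial F$, we define the \emph{body}
\[F^{\mathcal Q}=F+\sum_{Q\in\mathcal Q}T(Q).\]
By Lemma~\ref{lem:fan},
\begin{equation}\label{eq:body}
\partial F^{\mathcal Q}\in\sum_{Q\in\mathcal Q}\sigma(Q)+\mathcal Z .
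\end{equation}
If all segments are single edges, then $F^{\mathcal Q}=F$.

\begin{LEM}\label{lem:change}
Suppose that $\Phi$ is not marked. Let $\mathcal Q$ and $\mathcal Q'$ be divisions of the boundary of a displayed bond $F$, each with at most $M$ segments. Then $F^{\mathcal Q}$ is marked if and only if $F^{\mathcal Q'}$ is marked.
\end{LEM}

\begin{proof}
Cutting at all ends of segments of both divisions gives a common refinement with at most $3M$ segments. It can be reached from either division by cutting one segment at a time. So it suffices to consider one such step, in which $Q$ is cut at $x$ into $Q_1$ and $Q_2$.

Using $x$ as the apex of all three fans, we see that the body changes by
\[T(Q)+T(Q_1)+T(Q_2)=T(x,\sigma(Q))+T(x,\sigma(Q_1))+T(x,\sigma(Q_2)).\]
The three sets on the right are marked, and their cells involve at most five sides. By~\eqref{eq:body} and Lemma~\ref{lem:frame}, we may add them one at a time to either of the two bodies. Hence one body is marked if and only if the other is.
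\end{proof}

\begin{PROP}\label{prop:complete}
If $\tw(G)<k$, then $\Phi$ is marked.
\end{PROP}

\begin{proof}
Suppose not. We show by induction on $\abs{F}$ that $F^{\mathcal Q}$ is marked for every displayed bond $F$ and every division $\mathcal Q$ of $\partial F$ with at most $M$ segments. By Lemma~\ref{lem:change}, it suffices to do so for one division.

If $F$ is a single face, we take the division into three edges. Then $F^{\mathcal Q}=F$ is marked by the first rule.

Otherwise, take $F_1$ and $F_2$ from Lemma~\ref{lem:split}. The division in Lemma~\ref{lem:division} restricts to divisions $\mathcal Q$, $\mathcal Q_1$ and $\mathcal Q_2$ of $\partial F$, $\partial F_1$ and $\partial F_2$. Each segment occurs in exactly two of them, so
\[F^{\mathcal Q}=F_1^{\mathcal Q_1}+F_2^{\mathcal Q_2}.\]
The two bodies on the right are marked by the induction hypothesis. By~\eqref{eq:body}, their boundaries are sums of sides from one frame. So $F^{\mathcal Q}$ is marked by Lemma~\ref{lem:frame}, which completes the induction.

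Now let $f$ be a face. The set $\Phi\setminus\{f\}$ is a displayed bond, and it equals its body for the division into three edges. Thus $\Phi\setminus\{f\}$ and $\{f\}$ are both marked. By Lemma~\ref{lem:frame}, so is $\Phi$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:model}]
We run the marking algorithm. If $\Phi$ is marked, Lemma~\ref{lem:sound} gives a cover of $E$, which is a partial decomposition of $E$. Otherwise, $\tw(G)\ge k$ by Proposition~\ref{prop:complete}.
\end{proof}

\section{Classes of Graphs Excluding a Minor}
\label{section:minorfree}

In this section, we extend Proposition~\ref{prop:surface} to minor-free graphs and derive our main results.

\begin{PROP}\label{prop:minorfree}
For every graph $H$ there is an integer $a$ such that, given an $H$-minor-free graph $G$ and $W\subseteq V$, an $a$-model of $(G,W)$ can be computed in polynomial time.
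\end{PROP}

We use two known results. The first is the structure theorem of Robertson and Seymour~\cite{RS16}, in the form that also describes how the parts are attached; see \cite{DKMW12} for this form and \cite{DHK05,KW11,GKR13} for algorithms.

\begin{THM}[Robertson and Seymour~\cite{RS16}]\label{thm:structure}
For every graph $H$ there is an integer $b$ such that every $H$-minor-free graph $G$ has a rooted tree decomposition in which each node $t$ satisfies the following. There are a set $R\subseteq B_t$ with $\abs{R}\le b$ and subgraphs with $G[B_t]-R=G_0\cup G_1\cup\dots\cup G_r$ and $r\le b$, such that:
\begin{enumerate}
\item $G_0$ is embedded in a surface of Euler genus at most $b$.
\item The \emph{vortices} $G_1,\dots,G_r$ are pairwise disjoint. The vertices $u_{j,1},u_{j,2},\dots$ common to $G_j$ and $G_0$ lie in this order on the boundary of a disc. The graph $G_j$ has a path decomposition $X_{j,1},X_{j,2},\dots$ with $u_{j,i}\in X_{j,i}$ and $\abs{X_{j,i}}\le b$.
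\item If $t'$ is the parent of $t$, then $B_t\cap B_{t'}\subseteq R$.
\item If $t'$ is a child of $t$, then $(B_t\cap B_{t'})\setminus R$ is contained in some $X_{j,i}$, or in a set $S$ of at most three vertices of $G_0$ that lie on the boundary of a disc associated with $S$.
\item The interiors of all these discs are disjoint from each other and from $G_0$.
\end{enumerate}
The decomposition and these data can be computed in polynomial time.
\end{THM}

\begin{LEM}[Wood and Linusson~\cite{WL10}]\label{lem:rooted}
Let $S$ be a set of three vertices of a graph $P$. Then $P$ has a $K_3$ minor with one vertex of $S$ in each branch set, or $P$ has a vertex $v$ such that every component of $P-v$ contains at most one vertex of $S$.
\end{LEM}

\subsection{Construction of the Model}

\begin{proof}[Proof of Proposition~\ref{prop:minorfree}]
Apply Theorem~\ref{thm:structure}, and choose a node $t$ such that every component of $G-B_t$ has at most $\abs{W}/2$ vertices of $W$. We use the notation of that theorem for $t$.

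We first represent the parts attached to the surface. For each nonempty set $S$ as in item~4, let $P$ be the subgraph of $G$ induced by $S$ and by the vertices outside $B_t$ in the subtrees of the children assigned to $S$. We draw a graph $J$ in the disc of $S$.

\smallskip
\noindent\emph{Case 1. Some vertex $v$ of $P$ is such that each component of $P-v$ has at most one vertex of $S$.}
This always holds when $\abs{S}\le 2$. Let $J$ have vertex set $S\cup\{v\}$. We join $v$ to $x\in S\setminus\{v\}$ if $v$ has a neighbour in the component of $P-v$ that contains $x$.

\smallskip
\noindent\emph{Case 2. There is no such vertex.}
Let $J$ be a triangle on $S$. It bounds a face, which we prescribe to be kept.

\smallskip
In both cases, $J$ is a minor of $P$ in which each vertex of $S$ lies in its own branch set; in Case~2, this is Lemma~\ref{lem:rooted}. Moreover, the neighbourhood in $P$ of any component of $P-V(J)$ is a clique of $J$.

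Next, we put a new vertex $h_j$ into the disc of each vortex $G_j$, and join it to all vertices $u_{j,i}$. We extend the union of $G_0$, the graphs $J$ and these stars to a triangulation $\Gamma$. Let $U$ consist of the vertices of $G_0$ and of the graphs $J$. Different graphs $P$ share only vertices of $G_0$, so (M1) holds.

In the rotation at $h_j$, we give the label $X_{j,i}$ to the edge $h_ju_{j,i}$ and to all following edges before the next edge of the original star. Let $f_{j,i}$ be the face immediately after $h_ju_{j,i}$. All other labels are empty. A path has at most two edges at each $h_j$, so its labels contain at most $2b^2$ vertices.

To define $\varphi$, put $U^+=B_t\cup U$. A \emph{bridge} is either a single edge of $G[U^+]$, or the set of edges incident with a component of $G-U^+$. Its \emph{attachments} are its vertices in $U^+$. The bridges partition $E$. By the construction and items~3 and~4, the attachments of a bridge outside $R$ all lie on one face of $\Gamma$, or all lie in one set $X_{j,i}$. We map the entire bridge to that face or to $f_{j,i}$, respectively.

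Let $Y_f$ consist of $R$, the real vertices of $f$, and $X_{j,i}$ if $f=f_{j,i}$. Then $\abs{Y_f}\le 2b+3$, and $Y_f$ contains the attachments of every bridge mapped to $f$. The other vertices of such a bridge lie in one component of $G-B_t$. So (M4) follows from the choice of $t$.

It remains to check (M3). Let $v\in\bd(\varphi^{-1}(F))\setminus R$. Then $v$ is an attachment of two bridges, one mapped into $F$ and one not. If $v$ lies in no vortex, both faces contain $v$, and so $v\in V(\partial F)\cap U$.

Now let $v$ lie in $G_j$, and let $I$ be the interval of indices $i$ with $v\in X_{j,i}$. Suppose that $F$ contains some but not all of the faces $f_{j,i}$ with $i\in I$. Then an edge at $h_j$ between two of them lies in $\partial F$, and its label contains $v$. Otherwise, these faces are all in $F$ or all outside $F$, and one of the two bridges is mapped to a face on the other side that contains $v$. Then $v=u_{j,i}$ for some $i\in I$, and $f_{j,i}$ contains $v$ as well. Again, $v\in V(\partial F)\cap U$.

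We conclude that we have an $a$-model with $a=2b^2+2b+3$.
\end{proof}

\subsection{The Approximation Scheme}

\begin{THM}\label{thm:tradeoff}
For every graph $H$ there are a constant $c\ge1$ and an algorithm with the following property. Given an $H$-minor-free graph $G$ and positive integers $k$ and $\eta\ge\max\{2,\sqrt k\}$, it either returns a tree decomposition of $G$ of width at most $k+c\eta$ or correctly reports that $\tw(G)\ge k$. It runs in time $n^{O(1+k/\eta)}$.
\end{THM}

\begin{proof}
Induced subgraphs of $G$ are $H$-minor-free. So Proposition~\ref{prop:minorfree} and Theorem~\ref{thm:model} provide the procedure required in Proposition~\ref{prop:recursion}. For fixed $a$, both $M$ and $m$ are $O(1+k/\eta)$, which is $O(\eta)$. Hence $K+2s+1=k+O(\eta)$.
\end{proof}

For planar graphs, and for graphs of bounded genus given with an embedding, Proposition~\ref{prop:surface} can be used in this proof, and Theorem~\ref{thm:structure} is not needed.

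\begin{THM}\label{thm:main}
For every graph $H$ there is an algorithm that, given $\varepsilon\in(0,1]$ and an $H$-minor-free graph $G$ with $n$ vertices, computes a tree decomposition of $G$ of width at most $(1+\varepsilon)\tw(G)$ in time $f(\varepsilon)\,n+n^{O(1/\varepsilon)}$. The function $f$ and the hidden constant depend only on $H$.
\end{THM}

\begin{proof}
Let $k_0=\lceil(4c/\varepsilon)^2\rceil$. For each fixed $k_0$, Bodlaender's algorithm~\cite{Bod96} decides in linear time whether $\tw(G)\le k_0$, and if so yields an optimal decomposition. So we may assume that $\tw(G)>k_0$.

We apply Theorem~\ref{thm:tradeoff} for $k=k_0+1,k_0+2,\dots$ with $\eta=\lfloor\varepsilon k/(2c)\rfloor$, until a decomposition is returned. By the choice of $k_0$, we have $\eta\ge\sqrt k\ge2$ and $k/\eta=O(1/\varepsilon)$. We stop at some $k\le\tw(G)+1$, and the width is at most
\[(1+\varepsilon/2)(\tw(G)+1)\le(1+\varepsilon)\tw(G).\qedhere\]
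\end{proof}

Trying $k=1,2,\dots$ with $\eta=\lceil\sqrt k\rceil+1$ instead gives the following.

\begin{COR}
For every fixed graph $H$, given an $H$-minor-free graph of treewidth $k\ge1$, we can compute a tree decomposition of width $k+O(\sqrt k)$ in time $n^{O(\sqrt k)}$.
\end{COR}

\section{Conclusions}
\label{section:conclusions}

We have shown that treewidth admits a polynomial time approximation scheme on every proper minor-closed class. The proof has two parts. First, the separating curves of an optimal decomposition can be replaced by bodies with few sides, and addition modulo two keeps track of how the bodies fit together. Second, the overlaps between the bodies can be removed without increasing the width.

The exact complexity of planar treewidth remains open. Our result rules out a hardness proof with a constant multiplicative gap, unless P${}={}$NP. The main loss in our argument occurs in Lemma~\ref{lem:change}, where we need room for a few additional sides in order to move a corner of a body. Shorter sides need less room, but they lead to more corners, and hence to a larger exponent.

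Two further questions seem natural. Can the running time be improved to $f(\varepsilon)\,n^{O(1)}$? Does a similar scheme exist for the branchwidth of minor-free graphs? For the latter, one would need a version of Lemma~\ref{lem:split} that bounds each of the three boundaries separately.

\end{document}
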